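\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[A sharp count of cycles]{A sharp count of cycles of bounded height and the abscissa of Moriwaki's zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective scheme over $\Z$ with an ample Hermitian line bundle, and let $1\leq\ell<\dim X$. We prove that the logarithm of the number of effective $\ell$-cycles of height at most $T$ is asymptotic to $T^{\ell+1}/((\ell+1)!\,\mu^{\ell})$, where $\mu$ is the least height of a subvariety of dimension $\ell+1$. The order of growth was found by Moriwaki. Our result determines the abscissa of convergence of his zeta function of cycles, in every codimension, both for arithmetic varieties and over finite fields.
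\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec1}

\subsection{Counting cycles}

Let $X$ be a projective scheme over $\Z$. We do not assume flatness, so projective varieties over finite fields are included. An ample Hermitian line bundle $\ov H$ assigns a height to every cycle on $X$. Let $N_\ell(T)$ be the number of effective cycles of dimension $\ell$ and height at most $T$.

\begin{prob}\label{prob1}
Determine the growth of $N_\ell(T)$ as $T\to\infty$.
\end{prob}

For $\ell=0$ the problem is governed by the Hasse--Weil zeta function of $X$. Cycles of positive dimension were considered by Wan \cite{Wan} over finite fields, and by Moriwaki \cite{Mo04} over finite fields and over $\Z$. Throughout the paper we assume that $1\leq\ell<\dim X$.

\subsubsection{Heights}

A \emph{subvariety} is an integral closed subscheme, and dimension means Krull dimension. A subvariety is \emph{horizontal} if it is flat over $\Z$ and \emph{vertical} otherwise. Hermitian metrics are smooth and invariant under complex conjugation. Following \cite{Zh}, we call $\ov H$ \emph{ample} if $H$ is ample, the curvature form $\omega=c_1(\ov H)$ is semipositive, and for all large $k$ the group $H^0(X,kH)$ is generated by sections of supremum norm less than $1$. The height of a cycle $Z$ of dimension $j$ is the arithmetic intersection number
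\[
h(Z)=(\ov H^{\,j}\mid Z),
\]
see \cite{Fa,BGS}. If $Z$ lies over $\F_p$, then $h(Z)=\deg_H(Z)\log p$.

\subsubsection{The order of growth}

Moriwaki found the exponent in Problem \ref{prob1}.

\begin{thm}[\cite{Mo04}]\label{thmMor}
If $X$ is a projective arithmetic variety or a projective variety over a finite field, then
\[
0<\limsup_{T\to\infty}\frac{\log N_\ell(T)}{T^{\ell+1}}<\infty .
\]
\end{thm}

This led him to the zeta function
\[
\zeta_\ell(s)=\sum_{Z}\exp\left(-s\,h(Z)^{\ell+1}\right),
\]
where $Z$ runs over the effective $\ell$-cycles. Its abscissa of convergence is the upper limit in Theorem \ref{thmMor}.

\subsection{The abscissa of convergence}

Theorem \ref{thmMor} leaves the following question.

\begin{prob}\label{mainprob}
Compute the abscissa of convergence of $\zeta_\ell$, and decide whether the upper limit in Theorem \ref{thmMor} is a limit.
\end{prob}

Divisors on a smooth variety over a finite field can be counted by means of linear systems, see \cite{Wan,Mo04}. Over $\Z$ a bound for the height of a divisor controls only the mean of the logarithm of its equation, and not a norm of that equation. In higher codimension there are no linear systems at all. The closest results in that case are geometric. Eisenbud and Harris \cite{EH} computed the dimension of the Chow variety of curves in projective space, and Lehmann \cite{Le} treated cycles of any dimension. In large degree the biggest families consist of hypersurfaces in linear subspaces. We know of no earlier solution of Problem \ref{mainprob} for a general $X$.

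\subsection{Notation}\label{notation}

For a subvariety $Y\subset X$ of dimension $\ell+1$ we put
\[
\kappa(Y)=\frac{1}{(\ell+1)!\,h(Y)^{\ell}} .
\]
Let $\mu$ be the least height of such a subvariety. We call $Y$ \emph{minimal} if $h(Y)=\mu$, and we put $\kappa=1/((\ell+1)!\,\mu^\ell)$.

Line bundles are written additively. A section is \emph{small} if its supremum norm is at most $1$. On a scheme with no complex points all sections are small and all archimedean terms are omitted. We always take $T\geq1$. The positive constants $c,C,C_0,\ldots$ and those implied by $O(\cdot)$ never depend on $T$ or on the cycle being counted.

\subsection{Main results}

Our first result says that all but a negligible number of subvarieties are divisors in finitely many fixed subvarieties.

\begin{thm}\label{thmain1}
For every $\varepsilon>0$ there are finitely many subvarieties $Y_1,\ldots,Y_r\subset X$ of dimension $\ell+1$ with the following property. For all large $T$, at most $\exp(\varepsilon T^{\ell+1})$ subvarieties of dimension $\ell$ and height at most $T$ are contained in none of the $Y_i$.
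\end{thm}

The second one solves Problem \ref{mainprob}.

\begin{thm}\label{thmain2}
Let $X$ be a projective scheme over $\Z$, let $\ov H$ be ample and let $1\leq\ell<\dim X$. Then
\[
\lim_{T\to\infty}\frac{\log N_\ell(T)}{T^{\ell+1}}=\frac{1}{(\ell+1)!\,\mu^{\ell}},
\]
and this number is the abscissa of convergence of $\zeta_\ell$.
\end{thm}

The lower bound is a routine consequence of the Hilbert--Samuel formula, and the new part is the upper bound. The proof also describes a typical cycle.

\begin{cor}\label{cortyp}
For $0<\eta<1$ there is $c>0$ such that, for large $T$, all but a proportion $\exp(-cT^{\ell+1})$ of the effective $\ell$-cycles of height at most $T$ have a component of height at least $(1-\eta)T$ that lies in a minimal subvariety.
\end{cor}

For $\ell=1$ we obtain a count of algebraic points with no restriction on the degree. For $x\in X(\ov\Q)$ let $h_{\ov H}(x)$ be the height of the closure of $x$ divided by $[\Q(x):\Q]$.

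\begin{cor}\label{corpts}
Suppose that $\dim X_\Q\geq1$, and let $\mu_0$ be the least height of a horizontal subvariety of dimension $2$. Then
\[
\log\#\left\{x\in X(\ov\Q):[\Q(x):\Q]\,h_{\ov H}(x)\leq T\right\}\sim\frac{T^2}{2\mu_0}.
\]
\end{cor}

For example, take $X=\PP^n_\Z$ and the Fubini--Study metric on $\OO(1)$ multiplied by $e^{-a}$, with $a>0$. By \cite[Theorem 5.2.3]{BGS} a coordinate line has the least height, so $\mu_0=\frac12+2a$. The right hand side is then $T^2/(1+4a)$ for every $n\geq1$.

\subsection{Organization}

Section \ref{sec2} states the known results that we use. Section \ref{sec3} deals with codimension at least two and contains the proof of Theorem \ref{thmain1}. In Section \ref{sec4} we count divisors, and we prove Theorem \ref{thmain2} and the two corollaries. Section \ref{sec5} lists some remaining questions. Four auxiliary lemmas are postponed to Section \ref{sec6}.

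\section{Heights and volumes}\label{sec2}

We refer to \cite{BGS,Zh} for arithmetic intersection numbers. They are symmetric and multilinear, and they satisfy the projection formula. If $Z$ is a subvariety of dimension $j$ and $s$ is a nonzero rational section of $L_1$ on $Z$, then
\begin{equation}\label{eq:ind}
(\ov L_1\cdots\ov L_j\mid Z)=(\ov L_2\cdots\ov L_j\mid\dv s)-\int_{Z(\C)}\log\|s\|\;c_1(\ov L_2)\cdots c_1(\ov L_j).
\end{equation}
The pullback of an ample Hermitian line bundle is nef, and it is ample if the morphism is finite. Intersection numbers of nef bundles on effective cycles are nonnegative, and those of ample bundles on subvarieties are positive.

Ampleness persists when the metric is multiplied by a constant slightly greater than $1$. Hence
\begin{equation}\label{eq:deg}
\deg_H Z_\Q\leq C\,h(Z)
\end{equation}
for horizontal $Z$. There are finitely many effective cycles of bounded degree and height \cite[Theorem 3.2.5]{BGS}. Thus $N_\ell(T)$ is finite and $\mu$ is attained.

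Replacing $\ov H$ by $m\ov H$ multiplies heights in dimension $j$ by $m^j$. This does not affect our statements, so we may pass to a multiple of $\ov H$ whenever it is convenient.

\subsection{Volumes}

Let $Y$ be an integral projective scheme over $\Z$ of dimension $\ell+1$. Let $\hat h^0(\ov M)$ be the logarithm of the number of small sections of $\ov M$, and put
\[
\vol(\ov M)=\limsup_{k\to\infty}\frac{(\ell+1)!}{k^{\ell+1}}\,\hat h^0(k\ov M).
\]
The volume is homogeneous of degree $\ell+1$, so it extends to rational multiples of Hermitian line bundles.

\begin{thm}[Hilbert--Samuel formula, see \cite{Zh,Yu08}]\label{thmHS}
If $\ov H$ is ample on $Y$, then $\hat h^0(k\ov H)\sim h(Y)k^{\ell+1}/(\ell+1)!$.
\end{thm}

\begin{thm}[\cite{Yu09,Ch}; \cite{Cu} over a field]\label{thmKT}
Let $Y$ be regular and let $\ov L$ be nef with $\ov L^{\,\ell+1}>0$. Then every $\ov M$ satisfies
\[
\vol(\ov M)\,\big(\ov L^{\,\ell+1}\big)^{\ell}\leq\max\big\{0,\ov M\cdot\ov L^{\,\ell}\big\}^{\ell+1}.
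\]
\end{thm}

This is the isoperimetric inequality. It is the derivative at $t=0$ of the Brunn--Minkowski inequality for $\vol(\ov L+t\ov M)$.

\begin{thm}[Hodge index theorem]\label{thmHodge}
Let $Y$ be regular and let $\ov L$ be ample, with positive curvature.
\begin{enumerate}
\item Let $Y$ be vertical. If a divisor $D$ satisfies $D\cdot L^\ell=D^2\cdot L^{\ell-1}=0$, then $D$ is numerically trivial \cite{Kl}.
\item Let $Y$ be horizontal, and let $\ov D$ be a real linear combination of divisors with Hermitian metrics. If $D_\Q\cdot L_\Q^{\ell-1}=0$ and $\ov D^{\,2}\cdot\ov L^{\,\ell-1}=0$, then $D_\Q$ is a real linear combination of principal divisors \cite{Mo96}, \cite[\S2.2]{Mo13}.
\end{enumerate}
\end{thm}

\subsection{Plurisubharmonic functions}

Let $\theta$ be a K\"ahler form on a compact complex manifold. The $\theta$-plurisubharmonic ($\theta$-psh) functions with mean zero on each connected component form a compact subset of $L^1$. By Hartogs' lemma, if $\psi$ is continuous then $\varphi<\psi$ is an open condition on this set. See \cite{GZ} for both facts. We normalize so that $\log\|s\|$ is $c_1(\ov M)$-psh for a holomorphic section $s$ of $\ov M$.

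\subsection{Mahler measure}

For a nonzero polynomial $F$ in $n$ variables, $\log M(F)$ is the mean of $\log|F|$ on the unit torus. The function $M$ is multiplicative. By Jensen's formula, $M(F)$ is at least the modulus of the lexicographically leading coefficient of $F$. Moreover \cite[\S1.6]{BG},
\begin{equation}\label{eq:mahler}
2^{-n\deg F}|F|_\infty\leq M(F)\leq|F|_2,
\end{equation}
where the norms are those of the vector of coefficients.

\section{Cycles of codimension at least two}\label{sec3}

In this section we assume, as we may, that $X\subset\PP^N_\Z$ and $H=\OO(1)$.

We let $(R,n)$ be either $(\Z,\ell+1)$ or $(\F_p,\ell+2)$, and we put $A=R[x_1,\ldots,x_n]$. Let $A_k$ be the set of polynomials in $A$ of degree at most $k$ which, if $R=\Z$, also have all coefficients of modulus at most $e^k$. The \emph{size} of $F$ is the least integer $k\geq1$ with $F\in A_k$. In both cases
\[
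A_k-A_k\subset A_{k+1},\qquad ck^{\ell+2}\leq\log\#A_k\leq Ck^{\ell+2}.
\]
By \eqref{eq:mahler}, the factors of a nonzero element of $A_k$ lie in $A_{Ck}$.

\begin{thm}\label{thcodim}
Let $Y\subset X$ be a subvariety of dimension at least $\ell+2$ and let $\varepsilon>0$. There is a closed subset $Y_0\subsetneq Y$ such that, for large $T$, at most $\exp(\varepsilon T^{\ell+1})$ subvarieties $Z\subset Y$ of dimension $\ell$ and height at most $T$ are not contained in $Y_0$.
\end{thm}

\begin{proof}
Take $R=\Z$ if $Y$ is horizontal and $R=\F_p$ if $Y$ lies over $p$. Let $Q$ be the fraction field of $R$, and let $U$ be a nonempty standard affine chart of $Y$. The ring $\OO(U)$ has transcendence degree at least $n$ over $R$. By Lemma \ref{lemgen} it has generators $t_1,\ldots,t_r$, with $r\geq n$, any $n$ of which are algebraically independent.

Fix an integer $K\geq9$. Let $Y_0$ be the union of $Y\setminus U$ and the zero sets in $U$ of the functions $F(t_I)$, where $0\neq F\in A_K$ and $I\subset\{1,\ldots,r\}$ has $n$ elements. It is a proper closed subset. The constants below do not depend on $K$.

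Consider first those $Z\not\subset Y_0$ that are flat over $R$. Their function fields have transcendence degree $n-2$ over $Q$. Choose a transcendence basis $t_J$ for $Z$ among the $t_i$. For each $i\notin J$ choose a set $I\supset J\cup\{i\}$ of $n$ indices, and let $\mathfrak p_i$ be the kernel of
\[
A\longrightarrow\OO(Z\cap U),\qquad F\longmapsto F(t_I).
\]
It is a prime of codimension two that contains no nonzero element of $R\cup A_K$. If $F\in A_k$, then $F(t_I)$ is a polynomial in the affine coordinates of degree $O(k)$ with coefficients $e^{O(k)}$. By Lemma \ref{lemhilb}, $A_k$ has at most $\exp(C_0Tk^\ell)$ residues modulo $\mathfrak p_i$. Hence Lemma \ref{lemprimes} below applies to $\mathfrak p_i$.

The prime $\mathfrak p_i$ determines the minimal polynomial of $t_i|_Z$ over $Q(t_J)$. Its degree is $O(T)$, by B\'ezout's theorem and \eqref{eq:deg}. The generic point of $Z$ is a closed point of the finite $Q(t_J)$-scheme defined by these minimal polynomials. So $J$ and the $\mathfrak p_i$ determine $Z$ up to $O(T^r)$ choices, and the number of such $Z$ is at most
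\begin{equation}\label{eq:bound}
\exp\left(C\big(K^{-\ell}T^{\ell+1}+T^{1+\ell/2}\big)\right).
\end{equation}

It remains to count vertical $Z\not\subset Y_0$ when $Y$ is horizontal. Such a $Z$ lies over a prime $p$ with $K<\log p\leq T$, and its degree is at most $d=\lfloor T/\log p\rfloor$. Choose $\ell$ affine coordinates that form a transcendence basis for $Z$. Each remaining coordinate is related to them by an irreducible polynomial of degree at most $d$ in $\ell+1$ variables. As before, these polynomials determine $Z$ up to $d^N$ choices. This gives at most
\[
p^{Cd^{\ell+1}}\leq\exp\left(CK^{-\ell}T^{\ell+1}\right)
\]
subvarieties for each of at most $e^T$ primes, which is again within \eqref{eq:bound}. Since $1+\ell/2<\ell+1$, it suffices to take $K$ large.
\end{proof}

The next lemma is an arithmetic version of Halphen's classical method, in which a space curve is studied through a surface of low degree that contains it.

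\begin{lem}\label{lemprimes}
Let $C_0>0$ and $K\geq9$. Consider the primes $\mathfrak p\subset A$ of codimension two that contain no nonzero element of $R\cup A_K$ and satisfy
\begin{equation}\label{eq:hilbp}
\#(A_k\bmod\mathfrak p)\leq\exp(C_0Tk^\ell)\quad\text{for all }k\geq1 .
\end{equation}
Their number is at most \eqref{eq:bound}, with $C$ depending only on $A$ and $C_0$.
\end{lem}

\begin{proof}
For some $k=O(\sqrt T)$, the number $\#A_k$ exceeds the right hand side of \eqref{eq:hilbp}. Hence $\mathfrak p$ contains a nonzero element of size $O(\sqrt T)$, and therefore an irreducible factor $G$ of that element. The polynomial $G$ is not constant, and its size $g$ satisfies $K<g\leq C_1\sqrt T$.

Put $k=\lceil C_2T/g\rceil$. If $C_2$ is large enough, then $k\geq g$ and, by Lemma \ref{lemres},
\[
\log\#(A_k\bmod G)\geq cgk^{\ell+1}>C_0Tk^\ell .
\]
So two elements of $A_k$ are congruent modulo $\mathfrak p$ but not modulo $G$. Their difference $F\in A_{k+1}$ lies in $\mathfrak p$ and is prime to $G$. Thus $\mathfrak p$ corresponds to an irreducible component of $F=G=0$ over the fraction field of $R$. There are at most $g(k+1)$ such components.

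There are at most $\exp(CT^{1+\ell/2})$ choices for $G$. The ideal $(F,G)$ depends only on $G$ and on the residue of $F$ modulo $G$. By Lemma \ref{lemres} the number of these residues is at most
\[
\exp\left(Cg(k+1)^{\ell+1}\right)\leq\exp\left(C'g^{-\ell}T^{\ell+1}\right)\leq\exp\left(C'K^{-\ell}T^{\ell+1}\right).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmain1}}

We prove the statement for every closed subset $Y$ of $X$ and all $\varepsilon$, by Noetherian induction. If $Y$ is reducible, we apply it to the components with $\varepsilon/2$. Let $Y$ be irreducible. If $\dim Y\leq\ell$ there is at most one subvariety to count. If $\dim Y=\ell+1$ we take $Y_1=Y$. If $\dim Y\geq\ell+2$ we combine Theorem \ref{thcodim} with the statement for $Y_0$, both with $\varepsilon/2$. \qed

\section{Proof of Theorem \ref{thmain2}}\label{sec4}

In view of Theorem \ref{thmain1}, we have to count the prime divisors of a fixed and possibly singular subvariety.

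\begin{thm}\label{thdiv}
Let $Y\subset X$ be a subvariety of dimension $\ell+1$, and let $P_Y(T)$ be the number of its prime divisors of height at most $T$. Then
\[
\limsup_{T\to\infty}\frac{\log P_Y(T)}{T^{\ell+1}}\leq\kappa(Y).
\]
\end{thm}

We first give each divisor an equation whose poles and logarithm are $O(T)$. Compactness then replaces the bound on the height by one of finitely many bounds on weighted supremum norms. This last step is in the spirit of the work on balls of sections and on large deviations of zeros in \cite{BB,ZZ}.

\subsection{Equations for divisors}

All but finitely many prime divisors lift to the normalization of $Y$ with the same height, so we assume that $Y$ is normal. Its divisor class group is then finitely generated, by a theorem of Roquette \cite{Ka}.

By de Jong's theorem \cite[Theorems 4.1 and 8.2]{dJ}, there is a regular integral projective scheme $Y'$ with a surjective, generically finite morphism $\pi:Y'\to Y$. Let $\delta$ be its degree. Fix an ample $\ov L$ on $Y'$ whose curvature $\theta$ is a K\"ahler form. For large $m$, the bundle $m\pi^*\ov H-\ov L$ has a nonzero small section $\tau$. Indeed, it has a nonzero section for some $m$, and we can multiply by a power of a section of a multiple of $\ov H$ of norm less than $1$.

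Choose a nonzero section $s_0$ of a multiple of $H$ that vanishes on a large enough proper closed subset of $Y$. Then the affine sets $V=\{s_0\neq0\}$ and $V'=\pi^{-1}(V)$ have the following properties.
\begin{enumerate}
\item $V$ is regular and its divisor class group is trivial.
\item $V'\to V$ is finite and flat, $H$ is trivial on $V$, and $\tau$ has no zero on $V'$. In particular $L$ is trivial on $V'$.
\item If $Y$ is horizontal, there is a finite set $S$ of primes such that $Y'$ is smooth over $\Z[1/S]$, and the vertical components of $Y'\setminus V'$ are exactly the components of the fibres over $S$.
\end{enumerate}
For the last property we take $S$ large and multiply $s_0$ by the primes in $S$.

Let $E_1,\ldots,E_q$ be the components of the divisor $Y'\setminus V'$. By solving a Poisson equation, we give $\OO(E_j)$ a metric for which $c_1(\ov E_j)\,\theta^{\ell-1}$ is a locally constant multiple of $\theta^\ell$. We scale it so that the canonical section is small.

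Let $W$ be the real vector space of tuples $w=(w_1,\ldots,w_q,w_\infty)$, where the $w_j$ are real numbers and $w_\infty$ is a locally constant function on $Y'(\C)$ invariant under conjugation. Let $\ov D_w$ be $\sum w_j\ov E_j$ with its metric multiplied by $e^{-w_\infty}$. We define a symmetric form on $W$ by
\[
\langle w,w'\rangle=\ov D_w\cdot\ov D_{w'}\cdot\ov L^{\,\ell-1}.
\]

To a nonzero $f\in\OO(V')$ we attach a vector $w(f)\in W$ as follows. We put $w_j(f)=-\ord_{E_j}f$. Then $f$ is a section of $D_{w(f)}$, and its divisor $Z_f$ is the closure of its divisor on $V'$. We choose $w_\infty(f)$ so that the logarithm $\varphi_f$ of the norm of this section has $\theta^\ell$-mean zero on each component of $Y'(\C)$. Clearly $w(ff')=w(f)+w(f')$. The function $\varphi_f$ is $C\|w(f)\|\theta$-psh, and therefore
\begin{equation}\label{eq:L1}
\big\|\log|f|\big\|_{L^1(Y'(\C))}\leq C\|w(f)\|.
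\end{equation}

\begin{lem}\label{lemrad}
The radical $W_0$ of the form $\langle\cdot,\cdot\rangle$ is spanned by the vectors $w(u)$ with $u\in\OO(V')^\times$.
\end{lem}

\begin{proof}
If $u$ is a unit, then $\varphi_u$ is smooth with locally constant Laplacian, so it is zero. Thus $\ov D_{w(u)}$ is trivial and $w(u)\in W_0$. Conversely, let $w\in W_0$.

Suppose that $Y$ is vertical. The subspace $W_0$ is rational, so we may assume that $w$ is integral. Since $L$ is a combination of the $E_j$, Theorem \ref{thmHodge} shows that $D_w$ is numerically trivial. Over a finite field such a class is torsion. Hence a multiple of $D_w$ is the divisor of a function, which is a unit on $V'$.

Suppose that $Y$ is horizontal, and let $\OO_F=\OO(Y')$, the ring of integers of a number field $F$. Pairing $w$ with $(0,\ldots,0,1)$ shows that $D_w$ has degree zero on the generic fibre. By Theorem \ref{thmHodge}, $(D_w)_\Q$ is a real combination of principal divisors. By linear algebra over $\Q$, these can be taken to be divisors of functions that are units on $V'_\Q$.

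Outside $S$, every vertical prime divisor is a whole fibre of $Y'\to\Spec\OO_F$. As the class group of $F$ is finite, a power of each of our functions becomes a unit on $V'$ after multiplication by an element of $F^\times$. Subtracting from $w$ a combination of the corresponding vectors, we may assume that $D_w$ is vertical.

Now $\langle w,w\rangle=0$ and Zariski's lemma show that $D_w$ is a real combination of fibres of $Y'\to\Spec\OO_F$. So $\ov D_w$ comes from a real Arakelov divisor of $F$ supported over $S$ and at infinity. Some $E_j$ is horizontal, because $V'_\Q$ is affine of positive dimension. Pairing with this $E_j$ shows that the Arakelov divisor has degree zero. By Dirichlet's theorem it is a real combination of divisors of $S$-units of $F$, and these are units on $V'$.
\end{proof}

\begin{lem}\label{lemeq}
Let $Z$ be a prime divisor of $Y$ that meets $V$, with $h(Z)\leq T$. Then $Z\cap V$ has an equation $f\in\OO(V)$ with $\|w(f)\|\leq CT$.
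\end{lem}

\begin{proof}
Let $f$ be any equation of $Z\cap V$. Then $\pi_*Z_f=\delta Z$. Put $\ov B=m\pi^*\ov H$. The section $\tau$ is small and does not vanish identically on any component of $Z_f$. By \eqref{eq:ind},
\[
\big((\ov B-\ov L)\cdot\ov B^{\,i}\cdot\ov L^{\,\ell-1-i}\mid Z_f\big)\geq0\qquad(0\leq i<\ell).
\]
Adding these inequalities gives $(\ov L^{\,\ell}\mid Z_f)\leq m^\ell\delta T$.

Let $w'$ belong to a fixed integral basis of $W$. By \eqref{eq:ind},
\[
\langle w(f),w'\rangle=(\ov D_{w'}\cdot\ov L^{\,\ell-1}\mid Z_f)-\int\varphi_f\,c_1(\ov D_{w'})\,\theta^{\ell-1}.
\]
The integral vanishes by our choice of metrics. The first term is $O(T)$, because $C\ov L\pm\ov D_{w'}$ are ample for large $C$. Hence $w(f)$ is at distance $O(T)$ from $W_0$. By Lemma \ref{lemrad} there is $u'\in\OO(V')^\times$ with $w(fu')=O(T)$.

We must replace $u'$ by a unit of $V$. For a nonzero $g\in\OO(V)$, let $v(g)$ be the vector formed by the orders of $g$ along the components of $Y\setminus V$ and by the integrals of $\log|g|\,\omega^\ell$ over the components of $Y(\C)$. Let $\mathrm{Nm}$ be the norm from $V'$ to $V$. The divisor of a norm is the direct image of the divisor, and the logarithm of its modulus is the sum over the fibres. So \eqref{eq:L1} gives
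\[
v\big(f^\delta\,\mathrm{Nm}\,u'\big)=v\big(\mathrm{Nm}(fu')\big)=O(T).
\]
The group $\OO(V)^\times$ is finitely generated, so $\mathrm{Nm}\,u'=u^\delta u_0$ with $u\in\OO(V)^\times$ and $u_0$ in a fixed finite set. Replacing $f$ by $fu$, we get $v(f)=O(T)$.

Since $Y$ is normal, $s=fs_0^k$ is a regular section for some positive $k=O(T)$. The function $\log\|\pi^*s\|$ is $CT\theta$-psh, so in $L^1$ it is within $O(T)$ of a locally constant function. The measure $\pi^*\omega^\ell$ is smooth and has positive mass on each component of $Y'(\C)$. On each component, the integral of $\log\|\pi^*s\|$ against this measure is $O(T)$. Hence $\log\|\pi^*s\|$ itself is $O(T)$ in $L^1$.

By \eqref{eq:ind}, the effective divisor of $\pi^*s$ has $\ov L$-height $O(T)$, so it contains each $E_j$ with multiplicity $O(T)$. Thus the numbers $\ord_{E_j}f$ and the $L^1$ norm of $\log|f|$ are all $O(T)$, and the same follows for $w(f)$.
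\end{proof}

\begin{proof}[Proof of Theorem \ref{thdiv}]
We discard the finitely many divisors that do not meet $V$, and we represent the others by the equations of Lemma \ref{lemeq}. Put
\[
\Lambda(w,\varphi)=\ov D_w\cdot(\pi^*\ov H)^\ell+\int_{Y'(\C)}\varphi\;\pi^*\omega^\ell .
\]
By \eqref{eq:ind}, $\Lambda(w(f),\varphi_f)=\delta h(Z)\leq\delta T$. Let $\mathcal K\subset W\times L^1$ be the set of pairs $(w,\varphi)$ such that $\|w\|\leq C$, $\Lambda(w,\varphi)\leq\delta$, and $\varphi$ is a conjugation-invariant $C\theta$-psh function with mean zero on each component. This set is compact and independent of $T$. For a suitable $C$ it contains all the pairs $(w(f)/T,\varphi_f/T)$.

Fix a rational $\varepsilon>0$ and let $(w,\varphi)\in\mathcal K$. Since $\varphi$ is upper semicontinuous, we can choose a rational $b\in W$ and a smooth conjugation-invariant $\psi$ with
\[
w<b\ \text{ in every coordinate},\qquad\varphi<\psi,\qquad\Lambda(b,\psi)<\delta+\varepsilon .
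\]
The first two conditions are open in $\mathcal K$. Therefore finitely many pairs $(b,\psi)$ serve for all of $\mathcal K$.

Fix one of them, and let $\mathcal E_T$ be the set of our equations $f$ with $w(f)<Tb$ and $\varphi_f<T\psi$. Let $\ov M$ be $\ov D_b$ with its metric multiplied by $e^{-\psi}$. If $T$ is a sufficiently divisible integer, the elements of $\mathcal E_T$ are small sections of $T\ov M$.

If $T$ is also large, then $\varepsilon T\ov L$ has sections $e_1,\ldots,e_\delta$ of norm at most $1/\delta$ that are linearly independent over the function field of $Y$. To find them, take independent sections of a fixed multiple of $L$ and multiply them by a high power of a section of norm less than $1$. The map
\[
(f_1,\ldots,f_\delta)\longmapsto f_1e_1+\cdots+f_\delta e_\delta
\]
embeds $\mathcal E_T^{\,\delta}$ in the set of small sections of $T(\ov M+\varepsilon\ov L)$.

We have $(\ov M+\varepsilon\ov L)\cdot(\pi^*\ov H)^\ell\leq\delta+C\varepsilon$, with $C$ independent of $\varepsilon$, and $(\pi^*\ov H)^{\ell+1}=\delta h(Y)$. By Theorem \ref{thmKT},
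\[
\delta\log\#\mathcal E_T\leq\left(\frac{(\delta+C\varepsilon)^{\ell+1}}{(\delta h(Y))^{\ell}}+o(1)\right)\frac{T^{\ell+1}}{(\ell+1)!}.
\]
We sum the resulting bounds for $\#\mathcal E_T$ over the finitely many pairs $(b,\psi)$. As $P_Y$ is nondecreasing, the divisibility condition on $T$ can be dropped. Letting $\varepsilon\to0$ gives the result.
\end{proof}

\subsection{The upper bound}

Fix $\varepsilon>0$. By Theorems \ref{thmain1} and \ref{thdiv}, there is $C_1$ such that for every $t>0$ at most $C_1\exp((\kappa+\varepsilon)t^{\ell+1})$ subvarieties of dimension $\ell$ have height at most $t$. For $t\leq T$ we have $t^{\ell+1}\leq T^\ell t$. Lemma \ref{lemrankin}, applied to the subvarieties of height at most $T$, gives
\[
\log N_\ell(T)\leq(\kappa+\varepsilon)T^{\ell+1}+O(T^\ell).
\]

\subsection{Sharpness of the upper bound}

Let $\nu:\tilde Y\to Y$ be the normalization of a minimal subvariety, and put $k=\lfloor T/\mu\rfloor$. For a nonzero small section $s$ of $k\nu^*\ov H$, formula \eqref{eq:ind} gives
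\begin{equation}\label{eq:low}
0\leq h(\nu_*\dv s)=k\mu+\int_{\tilde Y(\C)}\log\|s\|\;\nu^*\omega^\ell\leq T .
\end{equation}
By Theorem \ref{thmHS} there are $\exp((\kappa+o(1))T^{\ell+1})$ such sections. We claim that the number of them that give the same cycle is bounded by a polynomial in $T$.

The cycle $\nu_*\dv s$ determines $\dv s$, except for the multiplicities of finitely many fixed prime divisors. These multiplicities are $O(T)$. Two sections with the same divisor differ by a unit $u$ of $\OO(\tilde Y)$, which is either a finite field or the ring of integers of a number field. In the second case, \eqref{eq:low} shows that the integral of $\log\|s\|$ over each component of $\tilde Y(\C)$ lies in $[-T,0]$. Hence $\log|u|=O(T)$ at every infinite place, which leaves polynomially many $u$. This proves the claim.

Therefore $\log N_\ell(T)\geq(\kappa+o(1))T^{\ell+1}$, and Theorem \ref{thmain2} is proved. \qed

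\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cortyp}]
Apply Theorem \ref{thmain1} with $\varepsilon=\kappa/2$, and apply Theorem \ref{thdiv} to those $Y_i$ that are not minimal. We find $\kappa'<\kappa$ such that $O(\exp(\kappa't^{\ell+1}))$ subvarieties of dimension $\ell$ and height at most $t$ lie in no minimal subvariety. Each component of an exceptional cycle is either of this kind or of height less than $(1-\eta)T$. So Lemma \ref{lemrankin} applies to the exceptional cycles with any
\[
a>\max\{\kappa',\ \kappa(1-\eta)^\ell\}.
\]
We take $a<\kappa$ and compare with Theorem \ref{thmain2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corpts}]
By \eqref{eq:deg} each point counted has $O(T)$ conjugates, so we may count horizontal subvarieties of dimension $1$ instead. These can only lie in horizontal $Y_i$. Hence Theorems \ref{thmain1} and \ref{thdiv} give the upper bound.

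For the lower bound we may assume that $X=Y$ is horizontal, of dimension $2$ and height $\mu_0$. By Corollary \ref{cortyp}, $N_1(T)\leq2P_Y(T)N_1(\eta T)$ for large $T$. Using Theorem \ref{thmain2} and letting $\eta\to0$, we get $\log P_Y(T)\geq(1+o(1))T^2/(2\mu_0)$. Only $e^{O(T)}$ of these prime divisors are vertical.
\end{proof}

\section{Open problems}\label{sec5}

\subsection{On Problem \ref{prob1}}

The proofs use Noetherian induction and compactness, and they give no rate of convergence.

\begin{prob}
Is $\log N_\ell(T)=\kappa T^{\ell+1}+O(T^\ell\log T)$ as $T\to\infty$?
\end{prob}

\subsection{On Problem \ref{mainprob}}

If $\ov H$ is only nef, there may be infinitely many cycles of height zero. This happens for the Weil height on projective space, where $\mu=0$.

\begin{prob}
Find the growth of the number of subvarieties whose Weil height and degree are both at most $T$.
\end{prob}

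\section{Auxiliary lemmas}\label{sec6}

\begin{lem}\label{lemhilb}
Let $X\subset\PP^N_\Z$ and $H=\OO(1)$, with a metric that makes $\ov H$ ample. Let $B\geq1$. There is $C$ such that, for every subvariety $Z\subset X$ of dimension $j\geq1$ and every $k\geq1$, the forms of degree $k$ with integer coefficients of modulus at most $e^{Bk}$ have at most $\exp(Ch(Z)k^j)$ distinct restrictions to $Z$.
\end{lem}

\begin{proof}
The Hilbert function of a projective variety of dimension $i$ and degree $d$ over a perfect field is at most $d\binom{k+i}{i}$, see \cite{Cha}. This proves the lemma for vertical $Z$.

Let $Z$ be horizontal and put $d=\deg Z_\Q$. The restrictions of all integer forms of degree $k$ form a lattice $\Gamma$ of rank at most $d\binom{k+j-1}{j-1}$. The difference of two of our forms has supremum norm at most $e^{C_1k}$. Suppose that its restriction equals $ms$, with $m$ a positive integer and $0\neq s\in\Gamma$. By \eqref{eq:ind},
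\[
0\leq h(\dv s)\leq kh(Z)+d\,(C_1k-\log m).
\]
So if $m$ is the least integer with $\log m>k(h(Z)/d+C_1)$, then distinct restrictions are distinct in $\Gamma/m\Gamma$. Their number is at most $m^{\operatorname{rank}\Gamma}$, and we conclude with \eqref{eq:deg}.
\end{proof}

\begin{lem}\label{lemres}
With the notation of Section \ref{sec3}, let $G\in A$ be irreducible and not constant, of size $g\geq9$. For $k\geq g$,
\[
cgk^{\ell+1}\leq\log\#(A_k\bmod G)\leq Cgk^{\ell+1},
\]
where $c$ and $C$ depend only on $A$.
\end{lem}

\begin{proof}
Fix an ample metric on $\OO(1)$ over $\PP^n_R$. The closure of $G=0$ has dimension $\ell+1$ and, by \eqref{eq:ind}, height $O(g)$. So the upper bound follows from Lemma \ref{lemhilb}.

For the lower bound, suppose first that $\deg G\geq g/(4n)$, which always holds if $R=\F_p$. Fix a monomial order that refines the degree. The number of monomials of degree at most $k$ that are not divisible by the leading monomial of $G$ is
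\[
\binom{k+n}{n}-\binom{k-\deg G+n}{n}\geq cgk^{n-1}.
\]
Distinct combinations of these monomials are incongruent modulo $G$. Each coefficient can take $p$ values if $R=\F_p$ and at least $e^k$ values if $R=\Z$. This gives the bound.

Suppose now that $R=\Z$ and $\deg G<g/(4n)$. Then $|G|_\infty>e^{g-1}$, and \eqref{eq:mahler} gives $M:=M(G)\geq e^{g/2}$. Put $D=\binom{k+n}{n}$. The multiples of $G$ of degree at most $k$ form a lattice $\Gamma$ of rank at most $D$. It has the basis $Gx^\alpha$, which we list in increasing lexicographic order of $\alpha$. Each Gram--Schmidt vector of this basis has the form $GP$, where $P$ is a real polynomial with leading coefficient $1$. Hence, as in Szeg\H{o}'s inequality,
\[
|GP|_2\geq M(G)M(P)\geq M.
\]
We have $\sum_{i\in\Z}e^{-(i+t)^2}<3$ for every real $t$. Summing over one coordinate at a time, we get
\[
\sum_{F\in\Gamma}e^{-|F|_2^2/M^2}\leq3^D .
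\]
So at most $(3e)^D$ elements of $\Gamma$ satisfy $|F|_2\leq M\sqrt D$.

The set $A_k$ contains at least $e^{gD/2}$ polynomials with coefficients in $[0,e^{g/2}]$. The difference of any two of them has norm at most $M\sqrt D$. Therefore they fall into at least $(e^{g/2}/(3e))^D\geq e^{gD/4}$ classes modulo $G$. Since $D\geq ck^{\ell+1}$, the lemma follows.
\end{proof}

\begin{lem}\label{lemgen}
Let $B\supset R$ be a finitely generated domain of transcendence degree at least $n$ over $R$. Then $B$ has generators $t_1,\ldots,t_r$, with $r\geq n$, any $n$ of which are algebraically independent over $R$.
\end{lem}

\begin{proof}
Start with $n$ algebraically independent elements. Suppose that any $n$ of $t_1,\ldots,t_i$ are independent, put $B_i=R[t_1,\ldots,t_i]$, and let $u\in B$.

For each set $J\subset\{1,\ldots,i\}$ of $n-1$ indices, let $K_J$ be the algebraic closure of the fraction field of $R[t_J]$ in that of $B$. The set of $b\in B_i$ with $u+b\in K_J$ is either empty or a coset of $B_i\cap K_J$. This subgroup has infinite index in $B_i$, because for $j\notin J$ the powers of $t_j$ are incongruent modulo $K_J$.

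A group is not a finite union of cosets of subgroups of infinite index \cite{Ne}. So we can choose $t_{i+1}=u+b$ outside all the $K_J$. Then any $n$ of $t_1,\ldots,t_{i+1}$ are independent, and $u\in B_{i+1}$. We repeat this for each $u$ in a finite set of generators of $B$.
\end{proof}

\begin{lem}\label{lemrankin}
Let $a,C_1>0$. Let $\mathcal F$ be a set of subvarieties of $X$ of dimension $\ell$ which, for every $t>0$, has at most $C_1\exp(aT^\ell t)$ members of height at most $t$. Then at most $\exp(aT^{\ell+1}+CT^\ell)$ effective cycles of height at most $T$ have all their components in $\mathcal F$. The constant $C$ does not depend on $T$ or on $\mathcal F$.
\end{lem}

\begin{proof}
We use Rankin's method. Put $\beta=aT^\ell+1$. The number of cycles in question is at most
\[
e^{\beta T}\prod_{Z\in\mathcal F}\big(1-e^{-\beta h(Z)}\big)^{-1}.
\]
Heights are bounded below by a positive constant. Hence the logarithm of the product is at most a constant times
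\[
\sum_{Z\in\mathcal F}e^{-\beta h(Z)}\leq\beta\int_0^\infty C_1e^{aT^\ell t-\beta t}\,dt=C_1\beta .\qedhere
\]
\end{proof}

\end{document}
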